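\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Pt}{\widetilde{P}}

\begin{document}

\title[Klein--Gordon systems at the critical weight]{Global solutions of quasilinear Klein--Gordon systems in 3D at the critical weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove small data global existence and scattering for quadratic quasilinear Klein--Gordon systems in three dimensions, with arbitrary masses and speeds, under the localization given by the weight $\jb{x}^{1/2}\log^{1/2}(2+|x|)$ in $L^2$. No angular regularity is required. Scattering fails for any smaller power of $\jb{x}$, and scattering in the weighted space fails for any smaller power of the logarithm. The existence result also applies to the Euler--Maxwell system for electrons.
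\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with small solutions of the systems
\begin{equation}\label{KG}
(\partial_t^2-c_\sigma^2\Delta+b_\sigma^2)u_\sigma=F_\sigma,\qquad \sigma=1,\ldots,d,
\end{equation}
on $\R^3$, where the masses $b_\sigma$ and the speeds $c_\sigma$ are arbitrary positive numbers. By the work of Ionescu--Pausader \cite{IP} and Deng \cite{De}, small smooth data lead to global solutions if they are sufficiently localized. Our aim is to determine how much localization is needed. The answer is the weight $\jb{x}^{1/2}$, which is critical for the scaling of the non-relativistic limit, corrected by half a power of a logarithm.

\subsection{Statement of the results}

The unknowns are real-valued and the nonlinearities are those of \cite{IP},
\begin{equation}\label{F}
F_\sigma=\sum_{j,k=1}^3\sum_{\nu=1}^dG^{jk}_{\sigma\nu}\,\partial_j\partial_ku_\nu+H_\sigma,\qquad G^{jk}_{\sigma\nu}=G^{jk}_{\nu\sigma}=G^{kj}_{\sigma\nu}.
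\end{equation}
Here the $G^{jk}_{\sigma\nu}$ are linear forms and the $H_\sigma$ are quadratic forms in $(u,\nabla_{t,x}u)$, with real constant coefficients. Let
\[
\Lambda_\sigma:=(b_\sigma^2-c_\sigma^2\Delta)^{1/2},\qquad U_\sigma:=\partial_tu_\sigma-i\Lambda_\sigma u_\sigma,\qquad f_\sigma:=e^{it\Lambda_\sigma}U_\sigma .
\]
With $\ell(\rho):=\log(2+\rho)$ and $a\geq0$, we define
\[
\|h\|_{Z_a}:=\big\|\jb{x}^{1/2}\ell(|x|)^a\jb{D}^{30}h\big\|_{L^2}.
\]

\begin{theorem}\label{T1}
Let $b_\sigma,c_\sigma>0$ be arbitrary and let $F$ be as in \eqref{F}. Fix an integer $N\geq1000$ and $a\geq1/2$. There is $\overline\varepsilon>0$ such that, if
\begin{equation}\label{data}
\|\jb{D}v_0\|_{H^N\cap Z_a}+\|v_1\|_{H^N\cap Z_a}=\varepsilon\leq\overline\varepsilon,
\end{equation}
then \eqref{KG} has a unique solution $u\in C([0,\infty):H^{N+1})\cap C^1([0,\infty):H^N)$ with $(u,\partial_tu)(0)=(v_0,v_1)$. This solution satisfies
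\begin{equation}\label{concl}
\sup_{t\geq0}\|f(t)\|_{H^{N-1}\cap Z_a}+\sup_{T\geq1}\int_T^{2T}\|U(t)\|_{W^{2,\infty}}\,dt\lesssim\varepsilon,\qquad \|U(t)\|_{H^N}\lesssim\varepsilon(1+t)^{C\varepsilon},
\end{equation}
and $f(t)$ converges in $H^{N-1}\cap Z_a$ as $t\to\infty$. If $a>5/2$ then, in addition,
\begin{equation}\label{concl2}
\sup_{t\geq0}\|U(t)\|_{H^N}+\int_0^\infty\|U(t)\|_{W^{2,\infty}}\,dt\lesssim\varepsilon.
\end{equation}
\end{theorem}

Both exponents in the weight $\jb{x}^{1/2}\ell(|x|)^{1/2}$ are optimal, in the following sense.

\begin{theorem}\label{T2}
(i) There is a semilinear system of the form \eqref{KG}--\eqref{F} such that, for every $s<1/2$ and $n\geq0$, it has nonzero time-periodic solutions with $\sum_{|\alpha|\leq n}\|\jb{x}^s\partial^\alpha(v_0,v_1)\|_{L^2}$ arbitrarily small. These solutions do not scatter, even in $L^2$.

(ii) There is a semilinear system of the form \eqref{KG}--\eqref{F} such that, for every $a\in[0,1/2)$, it has global solutions with arbitrarily small $\varepsilon$ in \eqref{data} and $\sup_{t\geq0}\|f(t)\|_{Z_a}=\infty$. In particular, Theorem \ref{T1} is false for the pure weight $\jb{x}^{1/2}$.
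\end{theorem}

\begin{remark}
(i) The decay in \eqref{concl} is the rate $t^{-1}$, averaged in time. Some averaging is unavoidable: the profiles $e^{iT\Lambda_\sigma}h$, with $h$ a fixed Schwartz function, show that free waves with data in the unit ball of $Z_a$ decay uniformly no faster than $t^{-1/2}\ell(t)^{-a}$.

(ii) We do not track the dependence of $\overline\varepsilon$ on the masses and speeds. We also do not decide whether small data in $H^N\cap Z_a$, $a<1/2$, can lead to blow-up in finite time.
\end{remark}

Our last result concerns the Euler--Maxwell system for electrons, normalized as in \cite{IP},
\begin{equation}\label{EM}
\begin{aligned}
&\partial_tn+\operatorname{div}((1+n)v)=0,&&\partial_tv+v\cdot\nabla v+c_1^2\nabla n+E+v\times B=0,\\
&\partial_tB+\nabla\times E=0,&&\partial_tE-c_2^2\nabla\times B=(1+n)v.
\end{aligned}
\end{equation}

\begin{theorem}\label{T3}
Let $c_1,c_2>0$, $N\geq1000$ and $a\geq1/2$. Assume that $n_0=-\operatorname{div}E_0$, that $B_0=\nabla\times v_0$, and that
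\[
\varepsilon:=\|(n_0,v_0,E_0,B_0)\|_{H^{N+1}}+\|\jb{D}(v_0,E_0)\|_{Z_a}
\]
is sufficiently small. Then \eqref{EM} has a unique solution in $C([0,\infty):H^{N+1})$ with these data. The bounds and the convergence in Theorem \ref{T1} hold for the variables $U$ defined in \eqref{UEM}.
\end{theorem}

\subsection{Comments and plan of the proof}

\subsubsection{Previous results.}
The scalar equation was treated by Klainerman \cite{Kl} and Shatah \cite{Sh}. For a single speed and non-resonant masses no weight is necessary; see Schottdorf \cite{Sc} for semilinear systems and Hou--Yin \cite{HY} for quasilinear equations. Different speeds create large sets of space-time resonances, in the sense of \cite{GMS}. The first results in this case are due to Germain \cite{Ge} and Germain--Masmoudi \cite{GM}.

Ionescu and Pausader \cite{IP} proved global existence under non-degeneracy conditions on the parameters. Their norm contains the weight $\jb{x}^{1\pm1/100}$ and pointwise bounds on the Fourier transform. Deng \cite{De} removed the conditions on the parameters. His data carry $1000$ derivatives and rotation vector fields, and his weight is about $\jb{x}^{5/6}$ at medium frequencies and $\jb{x}$ at high frequencies. The data in both papers satisfy \eqref{data} with $N=1000$ and $a=3$. For their smaller classes of data these papers also obtain integrable pointwise decay. Deng already uses a (very large) power of a logarithm to handle low frequencies, and the degenerate phase behind Theorem \ref{T2}(ii) is an example from his paper.

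The weight $|x|^{1/2}$ is familiar from quadratic Schr\"odinger equations in 3D with special structure, see \cite{NO,HM}. A critical Sobolev theory for the nonlinearities $u^2$ and $\overline u^2$ was obtained recently in \cite{BBC}. The class \eqref{KG} contains interactions that behave, for a long time, like the nonlinearity $|u|^2$, which these works do not cover. Such interactions are responsible for the logarithm.

\subsubsection{General strategy.}
As in \cite{IP}, we combine an energy estimate with a weighted estimate for the profile $f$, which we decompose into atoms localized in space and frequency. The difference is that the main estimate does not use the structure of the resonant set. It rests on a local smoothing inequality for sources supported in a narrow cone (Lemma \ref{smooth}), which plays the role of a pseudo-conformal image of Bourgain's bilinear estimate \cite{Bo}.

Consider two atoms at distance $R$ from the origin, of size $\gamma$ in the norm $\|\jb{x}^{1/2}\cdot\|_{L^2}$. We show that the times $t\leq R^2$ contribute $O(\gamma^2)$ to this norm. The times $R^2\leq t\leq R^{C}$ contribute $O(\ell(R)^{1/2}\gamma^2)$, since different dyadic times add up in $\ell^2$. For $t\geq R^C$ there is a power gain, which needs only a sublevel set bound for a polynomial of degree four. The estimate therefore closes in $Z_a$ if $a+1/2\leq2a$.

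Since we work at the critical weight, lost derivatives cannot be recovered by interpolation alone. We show instead that interactions between very different frequencies always gain a power of time or of distance.

Section \ref{S2} reduces Theorems \ref{T1} and \ref{T3} to two propositions, which are proved in Sections \ref{S3} and \ref{S4}. Section \ref{S5} contains the counterexamples. The linear estimates and the analysis of the phases are collected in Section \ref{S6}, which is independent of Sections \ref{S3}--\ref{S5}.

\section{Reductions and proofs of the main theorems}\label{S2}

\subsection{Local existence results}
We quote \cite[Propositions 2.1 and 2.2]{IP}, which impose no condition on the parameters. If the data lie in $H^{N+1}\times H^N$ and are small in $H^4\times H^3$, then \eqref{KG} has a unique solution in $C([0,1]:H^{N+1})\cap C^1([0,1]:H^N)$. There is an energy $\mathcal{E}\approx\|u\|_{H^{N+1}}^2+\|\partial_tu\|_{H^N}^2$ such that
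\begin{equation}\label{energy}
\mathcal{E}(t')-\mathcal{E}(t)\lesssim\int_t^{t'}\mathcal{E}(s)\mathcal{D}(s)\,ds,\qquad \mathcal{D}:=\|u\|_{W^{2,\infty}}+\|\partial_tu\|_{W^{1,\infty}}.
\end{equation}
The same holds for \eqref{EM}, for data in $H^{N+1}$ that are small in $H^4$, with $\mathcal{E}\approx\|(n,v,E,B)\|^2_{H^{N+1}}$ and $\mathcal{D}=\|(n,v,E,B)\|_{W^{1,\infty}}$. The two constraints in Theorem \ref{T3} are preserved by the flow.

\subsection{Definitions, function spaces, and the main propositions}
We write $\|\cdot\|$ for the norm of $L^2(\R^3)$. Implicit constants may depend on the system, on $N$ and on $a$. The letters $K,R,T$ denote numbers in $\{1,2,4,\ldots\}$. We work on a time interval $[0,T_0]$ and set $I_T:=[T,2T]\cap[0,T_0]$.

Let $P_K$ be the inhomogeneous Littlewood--Paley projections, and let $\Pt_K$ be fattened versions with $\Pt_KP_K=P_K$. Let $Q_1:=\one_{|x|<1}$ and $Q_R:=\one_{R/2\leq|x|<R}$ for $R\geq2$.

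By a \emph{CZ operator} we mean a multiplier $q(D)$ with $|\xi|^{|\alpha|}|\partial^\alpha q|\lesssim1$ for $|\alpha|\leq100$. Such operators are bounded on $L^2(\jb{x}^{\pm2}dx)$, since these are $A_2$ weights \cite[Chapter V]{St}. Also $\|\jb{x}e^{it\Lambda_\sigma}h\|\lesssim\jb{t}\|\jb{x}h\|$. Hence, as operators on $L^2$,
\begin{equation}\label{CZ}
\|Q_Rq(D)Q_{R'}\|+\jb{t}^{-1}\|Q_Re^{it\Lambda_\sigma}Q_{R'}\|\lesssim\min(R/R',R'/R).
\end{equation}

We use the variation spaces of \cite{KT,HHK}. For an $L^2$-valued function $h$ on an interval $I$, let
\[
\|h\|_{V^p(I)}:=\sup_I\|h\|+\sup_{t_0<\cdots<t_n}\Big(\sum_i\|h(t_{i+1})-h(t_i)\|^p\Big)^{1/p}.
\]
The space $U^p(I)$ is the atomic space generated by the step functions $\sum_i\one_{J_i}h_i$, with disjoint intervals $J_i$ and $\sum_i\|h_i\|^p\leq1$. We omit $I$ when $I=[0,T_0]$. Our main norms are
\[
\|h\|_{Y_a}^2:=\sum_RR\,\ell(R)^{2a}\|Q_Rh\|_{V^2}^2,\qquad \|h\|_X:=\|\jb{D}^{30}h\|_{Y_a}.
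\]
By \eqref{CZ} and Schur's test, CZ operators are bounded on $Z_a$ and on $Y_a$. Moreover,
\begin{equation}\label{XZ}
\sup_t\|h(t)\|_{Z_a}\lesssim\|h\|_X\lesssim\|h(0)\|_{Z_a}+\int_0^{T_0}\|\partial_th\|_{Z_a}\,dt.
\end{equation}

For $\mu=(\sigma,\pm)$ let $\Lambda_\mu:=\pm\Lambda_\sigma$, $U_{(\sigma,+)}:=U_\sigma$, $U_{(\sigma,-)}:=\overline{U_\sigma}$, and $f_\mu:=e^{it\Lambda_\mu}U_\mu$. We consider solutions $U\in C([0,T_0]:H^N)$ of systems
\begin{equation}\label{gen}
(\partial_t+i\Lambda_\sigma)U_\sigma=\mathcal{N}_\sigma .
\end{equation}
Here $\mathcal{N}_\sigma$ is a finite sum of terms $A_0(A_1U_\mu\cdot A_2U_\nu)$, where $A_i=q_i(D)\jb{D}^{n_i}$, the $q_i(D)$ are CZ operators, and $n_i\in\{0,1\}$ with $n_0+n_1+n_2\leq1$.

\begin{lemma}\label{local}
If $f(0)\in Z_a$, then $\|f\|_X$ is finite and continuous in $T_0$, and
\begin{equation}\label{loc}
\|\partial_tf(t)\|_{Z_a}\lesssim\jb{t}^2\|f(t)\|_{Z_a}\|U(t)\|_{H^N}.
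\end{equation}
\end{lemma}

\begin{proof}
Expand $\jb{D}^{30}\mathcal{N}_\sigma$ by the Leibniz rule. In each term one factor carries at most $16$ derivatives. Put the weight on that factor, put the other in $L^\infty$, and use \eqref{CZ}. This gives \eqref{loc}. The argument applies uniformly to the truncated weights $\min(\jb{x}^{1/2}\ell(|x|)^a,M)$, so Gronwall's inequality shows that $\|f(t)\|_{Z_a}$ is bounded on $[0,T_0]$. The remaining claims follow from \eqref{XZ}.
\end{proof}

In the next two propositions $a\geq1/2$, $N\geq1000$, and $U$ is a solution of \eqref{gen} with
\begin{equation}\label{boot}
\|f\|_X+\sup_{t\in[0,T_0]}(1+t)^{-1/100}\|U(t)\|_{H^N}\leq\delta\leq1.
\end{equation}

\begin{proposition}\label{P1}
We have $\|f-f(0)\|_X\lesssim\delta^2$, and $\int_{I_T}\|\partial_tf\|\,dt\lesssim\delta^2T^{-1/4}$ for every $T$.
\end{proposition}

\begin{proposition}\label{P2}
For every CZ operator $q(D)$ and every $T$,
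\[
\sum_KK^2\int_{I_T}\|q(D)P_KU(t)\|_{L^\infty}\,dt\lesssim\delta.
\]
If $a>5/2$, then the sum of these quantities over $T$ is also $O(\delta)$.
\end{proposition}

\subsection{Proof of Theorem \ref{T1}}
Since $u_\sigma=-\Lambda_\sigma^{-1}\Im U_\sigma$ and $\partial_tu_\sigma=\Re U_\sigma$, the system \eqref{KG} has the form \eqref{gen}, and $\|U(0)\|_{H^N\cap Z_a}\lesssim\varepsilon$. Assume \eqref{boot} with $\delta=M\varepsilon$, where $M$ is a large constant. Proposition \ref{P1} gives $\|f\|_X\lesssim\varepsilon+\delta^2$. Proposition \ref{P2} gives $\int_0^t\mathcal{D}\,ds\lesssim\delta\ell(t)$, so \eqref{energy} yields $\|U(t)\|_{H^N}\lesssim\varepsilon(1+t)^{C\delta}$. For small $\varepsilon$ this improves \eqref{boot}. The $H^4$ norm stays small by \eqref{XZ}. By Lemma \ref{local} and the local theory, the solution is global and \eqref{boot} holds for all $T_0$.

The quadratic variation of $f$ in $Z_a$ is bounded by $\|f\|_X$, so $f(t)$ converges in $Z_a$. Interpolating the second bound of Proposition \ref{P1} with the $H^N$ bound gives
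\[
\|f(t)-f(T)\|_{H^{N-1}}\lesssim\varepsilon T^{C\varepsilon-1/(4N)}\qquad\text{for }t\in[T,2T].
\]
This proves \eqref{concl} and the convergence in $H^{N-1}$. If $a>5/2$ then $\int_0^\infty\mathcal{D}\,ds\lesssim\varepsilon$, and \eqref{concl2} follows from Proposition \ref{P2} and \eqref{energy}. \qed

\subsection{Proof of Theorem \ref{T3}}
With $b_1=b_2=1$, let
\begin{equation}\label{UEM}
U_1:=|D|^{-1}\operatorname{div}(\Lambda_1E+iv),\qquad U_2:=|D|^{-1}\nabla\times(\Lambda_2^{-1}E+iv).
\end{equation}
It is shown in \cite[Section 2.4]{IP} that $U_1$ and the components of $U_2$ solve a system of the form \eqref{gen}. It is also shown there that $n,v,E,B$ are recovered from $\jb{D}U$ and $\jb{D}\overline{U}$ by CZ operators. Proposition \ref{P2} therefore controls $\mathcal{D}$, and the preceding argument applies without change. \qed

\section{Proof of Proposition \ref{P1}}\label{S3}

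\subsection{Decomposition into atoms}
For real $\rho\geq1$ we define the envelope
\[
\gamma_\rho:=\sum_{K,R}\min(\rho/R,R/\rho)^{1/100}K^{29}R^{1/2}\|Q_RP_Kf\|_{V^2}.
\]
By \eqref{boot} and the boundedness of CZ operators on $Y_a$,
\begin{equation}\label{env}
\sum_R\ell(R)^{2a}\gamma_R^2\lesssim\delta^2,\qquad \gamma_{\rho'}\leq\max(\rho/\rho',\rho'/\rho)^{1/100}\gamma_\rho .
\end{equation}

An \emph{atom} with parameters $(K,R)$ is a function $g=Q_Rq(D)P_Kf_\mu$, where $q(D)$ is a CZ operator. Its \emph{wave} is $e^{-it\Lambda_\mu}\Pt_Kg$. The sum of these waves over $R$ is $q(D)P_KU_\mu$.

Thus $\mathcal{N}_\sigma$ is a sum, over $K_1,K_2$ and $R_1\leq R_2$, of $O(1)$ terms of the form
\begin{equation}\label{terms}
K\,q(D)(u_1u_2),\qquad K:=\max(K_1,K_2),
\end{equation}
where $u_i$ is the wave of an atom $g_i$ with parameters $(K_i,R_i)$. The product $u_1u_2$ has frequency $O(K)$. Given a dyadic time $T$, we write $r_i:=R_i/\sqrt T$ and $n_i:=\sup_t\|g_i(t)\|$, the supremum being over the times under consideration.

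The estimates \eqref{disp} and \eqref{Str}, Lemma \ref{UV}, and H\"older's inequality give
\begin{equation}\label{L1L2}
\|u_1u_2\|_{L^1(I_T:L^2)}\lesssim\min\big(K^3T^{-1/2}R_1^{3/2}n_1n_2,\ K^2T^{1/4}\|g_1\|_{V^2}\|g_2\|_{V^2}\big).
\end{equation}
For the second bound we put both factors in $L^{8/3}_tL^4_x$. That bound also holds with $U^2(I_T)$ in place of $V^2$.

\begin{lemma}\label{atoms}
Let $g$ be an atom with parameters $(K,R)$, and let $r:=R/\sqrt T$. Then
\begin{align}
\|g\|_{V^2}&\lesssim K^{-29}R^{-1/2}\gamma_R,\label{a1}\\
\textstyle\int_{I_T}\|P_K\partial_tf\|\,dt&\lesssim K^{-25}T^{-1/4}\gamma_{\sqrt T}^2,\label{a2}\\
\|g\|_{V^1([T,T_0])}&\lesssim K^{-25}R^{-1/2}\jb{r}^{3/5}\gamma_R,\label{a3}\\
\|g\|_{U^2(I_T)}&\lesssim K^{-25}R^{-1/2}\ell(r)\gamma_R.\label{a4}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{a1} follows from \eqref{CZ} and \eqref{env}. For \eqref{a2}, we use the first bound in \eqref{L1L2} if $R_1\leq\sqrt T$ and the second otherwise. By \eqref{env},
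\[
\sum_{R_1\leq\sqrt T,\,R_2\geq R_1}\frac{R_1\gamma_{R_1}\gamma_{R_2}}{T^{1/2}R_2^{1/2}}+\sum_{R_1,R_2>\sqrt T}\frac{T^{1/4}\gamma_{R_1}\gamma_{R_2}}{(R_1R_2)^{1/2}}\lesssim T^{-1/4}\gamma^2_{\sqrt T}.
\]
The frequency factor is $\max(K_1,K_2)^4(K_1K_2)^{-29}$, and only the terms with $\max(K_1,K_2)\gtrsim K$ contribute. This proves \eqref{a2}.

Summing \eqref{a2} over the later dyadic intervals gives \eqref{a3}, because $T^{-1/4}\gamma_{\sqrt T}\lesssim R^{-1/2}\jb{r}^{3/5}\gamma_R$. Finally, \eqref{a4} follows from \eqref{a1}, \eqref{a3} and Lemma \ref{UV}.
\end{proof}

The second claim of the proposition follows from \eqref{a2}. In the rest of this section we write $\Lambda_1,\Lambda_2$ for the signed symbols of $u_1,u_2$ and $\Lambda_3>0$ for the symbol of the output. Let
\[
\B[F](t):=\int_0^te^{is\Lambda_3}F(s)\,ds,\qquad \B_J:=\B[\one_Ju_1u_2].
\]
The times $t\leq1$ contribute $O(\delta^2)$ to $\|f-f(0)\|_X$, by \eqref{XZ} and \eqref{loc}. It remains to prove that
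\begin{equation}\label{goal}
\sum_{K_1,K_2}\sum_{R_1\leq R_2}K^{31}\|\B_{[1,T_0]}\|_{Y_a}\lesssim\delta^2.
\end{equation}

We first dispose of the spatial tails. Let $Q^L:=\sum_{R\leq L^{1.001}}Q_R$.

\begin{lemma}\label{tails}
If $J\subseteq[0,2L]$ and $R_2\leq L$, then
\[
\|\B_J\|_{Y_a}\lesssim\ell(L)^a\|Q^L\B_J\|_{Y_0}+L^{-10}K^2n_1n_2.
\]
Moreover, $\|Q^Lh\|_{Y_0}\lesssim L^{0.501}\|h\|_{V^2}$ for every $h$.
\end{lemma}

\begin{proof}
All derivatives of positive order of the symbols $\Lambda_i$ are bounded. Hence, for $t\leq2L$ and every integer $M$,
\[
\|\jb{x}^Me^{it\Lambda_3}(u_1u_2)\|\lesssim_M\|u_1\|_{L^\infty}\|(L+|x|)^Mu_2\|\lesssim_M K^{3/2}L^Mn_1n_2.
\]
Taking $M$ large controls the terms with $R>L^{1.001}$. The last claim is clear.
\end{proof}

\subsection{The critical estimates}
The next two lemmas use no information on the resonances. We write $Q_{\geq\rho}:=\sum_{R\geq\rho}Q_R$. The cones $\Gamma_v$ are defined in \eqref{cones}.

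\begin{lemma}\label{inner}
Let $\rho\geq1$ and let $J\subseteq[\rho^2,T_0]$ be an interval. Assume that $g(t)$ is supported in $\{|x-x_0|\lesssim\rho\}$, and let $u:=e^{-it\Lambda_1}\Pt_{K_1}g$. Then, for every $G$ supported in $J\times\R^3$,
\[
\|Q_{\geq\rho_0}\B[uG]\|_{Y_0}\lesssim K^6\rho\,\|g\|_{U^2(J)}\|t^{-1/2}G\|_{L^2_{t,x}},
\]
where $\rho_0=\max(2,4|x_0|)$. If $x_0=0$ one may take $\rho_0=1$.
\end{lemma}

\begin{proof}
We use the cones with vertex $x_0$ and aperture $\lambda=1/\rho$. By Lemma \ref{smooth} and the Cauchy--Schwarz inequality, the left-hand side is bounded by a constant times
\[
\lambda^{1/2}\sum_v\|tuG\|_{L^2(\Gamma_v)}\leq\lambda^{1/2}\Big(\sum_v\|\one_Jt^{3/2}u\|^2_{L^\infty(\Gamma_v)}\Big)^{1/2}\|t^{-1/2}G\|_{L^2_{t,x}}.
\]
The claim now follows from Lemma \ref{cone}(i).
\end{proof}

\begin{lemma}\label{outer}
If $R_1>\sqrt T$, then
\[
\|\B_{I_T}\|_{Y_0}\lesssim K^{10}(R_1R_2)^{1/2}r_2^{-1/6}\|g_1\|_{U^2(I_T)}\|g_2\|_{U^2(I_T)}.
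\]
\end{lemma}

\begin{proof}
Normalize both $U^2$ norms to be $1$, and restrict all functions to $t\in I_T$. By \eqref{L1L2}, the scales $R<16R_1$ contribute at most $CK^2R_1^{1/2}T^{1/4}=CK^2(R_1R_2)^{1/2}r_2^{-1/2}$. It remains to estimate $Q_{\geq16R_1}\B_{I_T}$.

Cut $g_1$ into $O(r_1^3)$ pieces supported in disjoint cubes of side $\sqrt T$. The $U^2$ norms of the pieces add up to $O(r_1^{3/2})$, as one checks on step functions by the Cauchy--Schwarz inequality. Lemma \ref{inner} with $\rho=\sqrt T$, applied to each piece, gives
\begin{equation}\label{thin}
\|Q_{\geq16R_1}\B[u_1G]\|_{Y_0}\lesssim K^6r_1^{3/2}\|G\|_{L^2_{t,x}}
\end{equation}
for every $G$ supported in $I_T\times\R^3$.

We now use the cones with vertex $0$ and aperture $\lambda=R_2/T$. Let $\alpha_v$ and $\beta_v$ be the norms of $u_1$ and $u_2$ in $L^{10/3}(\Gamma_v)$. By Lemma \ref{cone}(ii), both sequences have $\ell^2$ norm $O(K^4)$. For $A>0$ let
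\[
E:=\bigcup_v\{(t,x)\in\Gamma_v:|u_1(t,x)|>A\alpha_v\}.
\]
Then $|E\cap\Gamma_v|\leq A^{-10/3}$ and $\|\one_{E^c}u_1\|_{L^5(\Gamma_v)}\leq A^{1/3}\alpha_v$. By H\"older's inequality,
\[
\|\one_Eu_2\|_{L^2(\Gamma_v)}\leq A^{-2/3}\beta_v,\qquad \|\one_{E^c}u_1u_2\|_{L^2(\Gamma_v)}\leq A^{1/3}\alpha_v\beta_v.
\]
We apply \eqref{thin} with $G=\one_Eu_2$, and Lemma \ref{smooth} to each function $\one_{E^c\cap\Gamma_v}u_1u_2$. Since $\lambda^{1/2}T=(R_2T)^{1/2}$, we obtain
\[
\|Q_{\geq16R_1}\B_{I_T}\|_{Y_0}\lesssim K^{10}\big(r_1^{3/2}A^{-2/3}+(R_2T)^{1/2}A^{1/3}\big).
\]
With $A=r_1^{3/2}(R_2T)^{-1/2}$, both terms in parentheses are equal to $r_1^{1/2}(R_2T)^{1/3}=(R_1R_2)^{1/2}r_2^{-1/6}$.
\end{proof}

\subsection{Estimates with a power gain}
The phase of the interaction is
\[
\Phi(\xi_1,\xi_2):=\Lambda_3(\xi_1+\xi_2)-\Lambda_1(\xi_1)-\Lambda_2(\xi_2).
\]
Fix $T$ and $\rho\in[T^{1/2},T^{3/5}]$, assume that $R_1,R_2\leq\rho$, and set $\omega:=\rho T^{-0.99}$. Let $m$ be a symbol with $|\partial^\alpha m|\lesssim_\alpha\rho^{|\alpha|}$. The Fourier transform of $e^{is\Lambda_3}(u_1\cdot m(D)u_2)$ is a constant multiple of
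\begin{equation}\label{osc}
\int e^{is\Phi(\xi-\eta,\eta)}m(\eta)\,\widehat{\Pt_{K_1}g_1}(\xi-\eta)\,\widehat{\Pt_{K_2}g_2}(\eta)\,d\eta .
\end{equation}

Let $\varphi$ be a smooth even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $s\in I_T$ we may insert in \eqref{osc} the cutoff
\begin{equation}\label{cutoff}
\varphi\big(|\nabla\Lambda_1(\xi-\eta)-\nabla\Lambda_2(\eta)|/\omega\big),
\end{equation}
at the cost of an error $O(K^2T^{-20}n_1n_2)$ in $L^2$. Indeed, $\|\partial^\alpha\widehat{g_i}\|\lesssim\rho^{|\alpha|}n_i$, so on the complement each integration by parts in $\eta$ gains a factor $(\rho+\omega^{-1})/(T\omega)\lesssim T^{-0.01}$. Let $S$ be the set of pairs $(\xi_1,\xi_2)$, in the supports of the symbols of $\Pt_{K_1}$ and $\Pt_{K_2}$, for which $|\nabla\Lambda_1(\xi_1)-\nabla\Lambda_2(\xi_2)|\leq2\omega$.

\begin{lemma}\label{NF}
Assume that $|\Phi|\geq\kappa$ on $S\cap\{\xi_2\in\operatorname{supp}m\}$, where $0<\kappa\leq1$. Then, for every interval $J\subseteq I_T$,
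\[
\Big\|\int_Je^{is\Lambda_3}(u_1\cdot m(D)u_2)\,ds\Big\|\lesssim K^{5/2}\kappa^{-1}\omega^{3/2}\|g_1\|_{V^1(I_T)}\|g_2\|_{V^1(I_T)}.
\]
\end{lemma}

\begin{proof}
Writing $g_i(s)=g_i(T)+\int_T^s\partial_tg_i\,dt$ and using Minkowski's inequality, we may assume that the $g_i$ do not depend on time. Insert the cutoff \eqref{cutoff}, and use $|\int_Je^{is\Phi}ds|\leq2/\kappa$. For fixed $\xi_2$, the section of $S$ has measure $O(K^5\omega^3)$ by \eqref{Hess}. By the Cauchy--Schwarz inequality, for every $h\in L^2$,
\[
\iint_S|\widehat{g_1}(\xi_1)\widehat{g_2}(\xi_2)h(\xi_1+\xi_2)|\,d\xi_1d\xi_2\lesssim(K^5\omega^3)^{1/2}\|g_1\|\|g_2\|\|h\|.
\]
The claim follows by duality.
\end{proof}

We will combine this lemma with the elementary inequality
\begin{equation}\label{interp}
\|\B_{I_T}\|_{V^2}^2\lesssim\|u_1u_2\|_{L^1(I_T:L^2)}\,\sup_{J\subseteq I_T}\Big\|\int_Je^{is\Lambda_3}(u_1u_2)\,ds\Big\|.
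\end{equation}

\begin{lemma}\label{late}
If $T\geq T_1:=(KR_2)^{10^6}$, then
\[
\|\B_{I_T}\|_{Y_a}\lesssim T^{-1/400}\|g_1\|_{V^1(I_T)}\|g_2\|_{V^1(I_T)}.
\]
\end{lemma}

\begin{proof}
Normalize the $V^1$ norms to be $1$. We write $\lesssim_*$ for inequalities that hold up to a factor $(KR_2)^{100}\leq T^{1/10000}$. We may assume that $T$ is large. We use only that both atoms are supported in $|x|\leq\max(R_1,R_2)$, so we may relabel them in such a way that the speeds satisfy $c_2\leq c_1$. Take $\rho=T^{1/2}$, so that $\omega=T^{-0.49}$. The functions $\widehat{g_i}$ and $\nabla\widehat{g_i}$ are $\lesssim_*1$ pointwise. We distinguish the two cases of Lemma \ref{phase}(ii).

In the parallel case, let $H$ be the function whose Fourier transform is \eqref{osc}, with $m=1$ and with the cutoff \eqref{cutoff} inserted. For fixed $\xi$, the variable $\eta$ lies in a ball of radius $O(K^3\omega)$, and $|\nabla_\xi[\Phi(\xi-\eta,\eta)]|\lesssim K^3\omega$. Since $\omega^{-1}\leq T\omega$, it follows that
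\[
\|H\|_{L^1(I_T:L^2)}\lesssim_*T\omega^3,\qquad \|xH\|_{L^1(I_T:L^2)}\lesssim_*T^2\omega^4.
\]
Hence $H$ contributes $\lesssim_*T^{3/2}\omega^{7/2}\leq T^{-1/5}$ to the $Y_0$ norm. The claim follows from Lemma \ref{tails} with $L=T$.

In the other case, let $p$ be the polynomial from Lemma \ref{phase}(ii), and let
\[
\chi(\eta):=\varphi\big(T^{1/10}p(|\nabla\Lambda_2(\eta)|^2)\big).
\]
Since $p\neq0$ has degree at most four, \eqref{Hess} shows that $\operatorname{supp}\chi\cap\{|\eta|\lesssim K\}$ has measure $\lesssim_*T^{-1/40}$. Therefore, using \eqref{disp} for $u_1$,
\[
\|u_1\cdot\chi(D)u_2\|_{L^1(I_T:L^2)}\lesssim_*T^{-1/2-1/80}.
\]
For $m=1-\chi$, Lemma \ref{phase}(ii) shows that Lemma \ref{NF} applies with $\kappa\approx T^{-1/10}/K$. This part is thus $\lesssim_*T^{1/10}\omega^{3/2}\leq T^{-0.6}$. By \eqref{interp} and \eqref{L1L2}, $\|\B_{I_T}\|_{V^2}\lesssim_*T^{-1/2-1/160}$. We conclude again by Lemma \ref{tails}.
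\end{proof}

\subsection{Summation}
Let $C_1$ be the constant in Lemma \ref{phase}(i). We split the sum \eqref{goal} according to the ratio of the frequencies.

\subsubsection*{Comparable frequencies}
Assume that $K<C_1\min(K_1,K_2)$. We divide the times into three ranges, and use Lemmas \ref{atoms} and \ref{tails} in each.

For $T<R_1^2$ we apply Lemma \ref{outer} and \eqref{a4}, with $L=R_2^2$. The total contribution is at most a constant times
\[
K^{-40}\ell(R_2)^a\gamma_{R_1}\gamma_{R_2}\sum_{T<R_1^2}r_2^{-1/6}\ell(r_2)^2\lesssim K^{-40}(R_1/R_2)^{1/8}\ell(R_2)^a\gamma_{R_1}\gamma_{R_2}.
\]

On the whole interval $J=[R_1^2,T_1]\cap[0,T_0]$ we apply Lemma \ref{inner} once, with $\rho=R_1$, $x_0=0$ and $G=\one_Ju_2$. Here $\|t^{-1/2}G\|_{L^2_{t,x}}\lesssim\ell(T_1)^{1/2}n_2$, and $\|g_1\|_{U^2(J)}$ is controlled by \eqref{a3} with $r=1$. With $L=T_1$, the contribution is at most a constant times
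\[
K^{-44}(R_1/R_2)^{1/2}\ell(T_1)^{a+1/2}\gamma_{R_1}\gamma_{R_2}.
\]

For $T\geq T_1$, Lemma \ref{late} and \eqref{a3} give a total of $O(K^{-50}(R_1R_2)^{-1/2}\gamma_{R_1}\gamma_{R_2})$.

Since $\ell(T_1)\lesssim\ell(K)\ell(R_2)$, these three bounds show that
\[
\|\B_{[1,T_0]}\|_{Y_a}\lesssim K^{-40}(R_1/R_2)^{1/8}\ell(R_2)^{a+1/2}\gamma_{R_1}\gamma_{R_2}.
\]
By \eqref{env}, the corresponding part of \eqref{goal} is at most a constant times
\[
\sum_R\ell(R)^{a+1/2}\gamma_R^2\leq C\sum_R\ell(R)^{2a}\gamma_R^2\lesssim\delta^2,
\]
where we used that $a\geq1/2$.

\subsubsection*{Separated frequencies}
Assume that $K\geq C_1\min(K_1,K_2)$. For each $T$ let $L:=\max(T,R_2)$. It suffices to prove that
\begin{equation}\label{sep}
K^{31}\|\B_{I_T}\|_{Y_a}\lesssim\delta^2K^{-1}L^{-1/1000},
\end{equation}
since this is summable in all the parameters.

Suppose first that $K\geq L^{1/1500}$. By \eqref{L1Linf} and \eqref{a4}, the wave of lower frequency has norm $O(\delta\ell(L))$ in $L^1(I_T:L^\infty)$. By \eqref{boot}, the other atom has $L^2$ norm $O(\delta T^{1/100}K^{-N})$ on $I_T$. Lemma \ref{tails} gives
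\[
\|\B_{I_T}\|_{Y_a}\lesssim\delta^2L^{0.52}K^{-N}\leq\delta^2L^{-0.08}K^{900-N},
\]
and \eqref{sep} follows.

Suppose now that $K\leq L^{1/1500}$. Since $1/70-17/1500>1/1000$, it is enough to show that
\begin{equation}\label{sep2}
\|\B_{I_T}\|_{Y_a}\lesssim\delta^2K^{-15}L^{-1/70}.
\end{equation}
If $R_2\geq T^{3/5}$, then $r_2\geq L^{1/10}$. When $R_1>\sqrt T$, Lemma \ref{outer} and \eqref{a4} give $\|\B_{I_T}\|_{Y_0}\lesssim\delta^2K^{-15}r_2^{-1/6}\ell(r_2)^2$. When $R_1\leq\sqrt T$, Lemma \ref{inner} gives $\|\B_{I_T}\|_{Y_0}\lesssim\delta^2K^{-19}(R_1/R_2)^{1/2}$, and $R_1/R_2\leq r_2^{-1}$. In both cases \eqref{sep2} follows from Lemma \ref{tails}.

If $R_2\leq T^{3/5}$, then $L=T$. Take $\rho=T^{3/5}$, so that $2\omega=2T^{-0.39}\leq K^{-3}$. By Lemma \ref{phase}(i), Lemma \ref{NF} applies with $m=1$ and $\kappa\approx1$. Together with \eqref{interp}, \eqref{L1L2}, \eqref{a1} and \eqref{a3}, it gives
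\[
\|\B_{I_T}\|_{V^2}^2\lesssim\delta^4K^{-44}\,T^{-1/2}\omega^{3/2}\cdot R_1^{1/2}R_2^{-1}\jb{r_2}^{6/5}\lesssim\delta^4K^{-44}T^{-1.085}.
\]
Here we used that $R_2^{-1/2}\jb{r_2}^{6/5}\lesssim1$ for $R_2\leq T^{3/5}$. By Lemma \ref{tails}, $\|\B_{I_T}\|_{Y_a}\lesssim\delta^2K^{-22}T^{-0.04}$. This proves \eqref{sep2} and completes the proof of Proposition \ref{P1}. \qed

\section{Proof of Proposition \ref{P2}}\label{S4}

Let $\theta(R,T):=\min\big((T/R)^{1/2},1,R/\sqrt T\big)$. By \eqref{L1Linf} and \eqref{a4},
\[
\sum_KK^2\int_{I_T}\|q(D)P_KU\|_{L^\infty}\,dt\lesssim\sum_R\theta(R,T)\,\ell(R/\sqrt T)\,\gamma_R.
\]
The sum of the right-hand side over $T$ is at most $C\sum_R\ell(R)^2\gamma_R$. If $a>5/2$ this is $O(\delta)$ by \eqref{env}, which proves the second claim.

For the first claim we have to remove the factor $\ell(R/\sqrt T)$. For $t\in I_T$ we write
\[
U_\sigma(t)=e^{-it\Lambda_\sigma}f_\sigma(T)+\int_T^te^{-i(t-s)\Lambda_\sigma}\mathcal{N}_\sigma(s)\,ds.
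\]
By \eqref{L1Linf} and \eqref{a1}, the first term contributes at most a constant times
\[
\sum_R\theta(R,T)\gamma_R\lesssim\gamma_{\sqrt T}+\gamma_T+\sum_{\sqrt T\leq R\leq T}\gamma_R\lesssim\delta.
\]
The last step uses the Cauchy--Schwarz inequality and \eqref{env}.

In the second term, consider one of the pieces \eqref{terms}. Take cones with vertex $0$ and aperture $\lambda\geq1/T$, restricted to $t\in I_T$. For fixed $s$, the function $\one_{\Gamma_v}u_1u_2(s)$ is supported in a ball of radius $O(\lambda T)$. By Minkowski's inequality and \eqref{L1Linf2}, the piece contributes $O(K^7\mathcal{M}_\lambda)$, where
\[
\mathcal{M}_\lambda:=(\lambda T)^{1/2}\ell(1/\lambda)\sum_v\|u_1u_2\|_{L^1_tL^2_x(\Gamma_v)}.
\]
We are free to choose $\lambda$. Write $\nu_i:=\|g_i\|_{U^2(I_T)}$.

If $R_1\leq\sqrt T$, take $\lambda=1/R_1$. Lemma \ref{cone}(i) and the Cauchy--Schwarz inequality give $\mathcal{M}_\lambda\lesssim K^6R_1\ell(R_1)\nu_1n_2$. By Lemma \ref{atoms}, these pieces add up to at most a constant times
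\[
\sum_{R_1\leq R_2}\ell(R_1)(R_1/R_2)^{1/2}\gamma_{R_1}\gamma_{R_2}\lesssim\sum_R\ell(R)\gamma_R^2\lesssim\delta^2.
\]

If $R_1>\sqrt T$, we use Lemma \ref{cone}(ii) in two ways. With $\lambda=R_1/T$, placing $u_1$ in $L^2_tL^\infty_x$ and $u_2$ in $L^2_{t,x}$, we get $\mathcal{M}_\lambda\lesssim K^4\ell(T)R_1\nu_1\nu_2$. With $\lambda=R_2/T$, placing both factors in $L^{8/3}_tL^4_x$, we get $\mathcal{M}_\lambda\lesssim K^8\ell(T)R_2^{1/2}T^{1/4}\nu_1\nu_2$. The smaller of the two is at most
\[
CK^8\ell(T)(R_1R_2)^{1/2}r_2^{-1/4}\nu_1\nu_2.
\]
By \eqref{a4} and \eqref{env}, these pieces add up to at most a constant times
\[
\ell(T)\sum_{\sqrt T<R_1\leq R_2}r_2^{-1/4}\ell(r_2)^2\gamma_{R_1}\gamma_{R_2}\lesssim\ell(T)\gamma_{\sqrt T}^2\lesssim\delta^2.
\]
In both cases the frequency factor is at most $K^{15}(K_1K_2)^{-25}$, which is summable. \qed

\section{Proof of Theorem \ref{T2}}\label{S5}

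\subsection{The power}
Consider the following system for two complex unknowns, that is, four real ones:
\[
(\partial_t^2-\Delta+1)\psi=\overline\psi\phi,\qquad(\partial_t^2-4\Delta+4)\phi=4\psi^2.
\]
Let $W$ be a positive solution of $-\Delta W+W=W^2$ on $\R^3$ in the Schwartz class \cite{Str}. For $\lambda\in(0,1)$ set $W_\lambda(x):=\lambda^2W(\lambda x)$ and $\tau:=(1-\lambda^2)^{1/2}$. Then $(\psi,\phi)=(e^{i\tau t}W_\lambda,e^{2i\tau t}W_\lambda)$ is a solution. For $0\leq s<1/2$ we have $\|\jb{x}^s\partial^\alpha W_\lambda\|\lesssim_\alpha\lambda^{1/2-s}$, which tends to $0$ with $\lambda$. These solutions do not scatter, because free waves tend to $0$ in $L^2_{\rm loc}$. This proves (i).

\subsection{The logarithm}
Consider the system
\[
(\partial_t^2-2\Delta+4)u_1=0,\qquad(\partial_t^2-\Delta+1)u_2=0,\qquad(\partial_t^2-\Delta+1)u_3=u_1u_2,
\]
whose solutions are global. We take $u_1(0)=h_1$, $u_2(0)=h_2$, and all the other data equal to zero. For each $t$, the map $(h_1,h_2)\mapsto f_3(t)\in Z_a$ is bilinear and bounded for the norm $\|\jb{D}\cdot\|_{H^N\cap Z_a}$. By the uniform boundedness principle and homogeneity, it suffices to show that these maps are not uniformly bounded.

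Let $R$ be large and $h_1=h_2=h$, where $\widehat h(\xi)=Re^{-R^2|\xi|^2}$. Then $\|\jb{D}h\|_{H^N\cap Z_a}\lesssim\ell(R)^a$. Since $u_i=\cos(t\Lambda_i)h$ for $i=1,2$,
\[
\widehat{f_3}(t,\xi)=c\sum_{\pm,\pm}\int_0^t\!\int e^{is(\Lambda_3(\xi)\pm\Lambda_1(\xi-\eta)\pm\Lambda_2(\eta))}\widehat h(\xi-\eta)\widehat h(\eta)\,d\eta\,ds.
\]
Take $t=R^{5/2}$ and $\xi\in\Omega:=\{R^{-3/2}\leq|\xi|\leq R^{-5/4}\}$. Three of the phases are bounded away from $0$ for $|\eta|\leq1/10$, and they contribute $O(1)$. The fourth is
\[
\Lambda_3(\xi)-\Lambda_1(\xi-\eta)+\Lambda_2(\eta)=\xi\cdot\eta+O(|\xi|^4+|\eta|^4).
\]
Replacing it by $\xi\cdot\eta$ produces an error $O(t^2R^{-5})=O(1)$. We compute the Gaussian integral in $\eta$ and substitute $s=Ry/|\xi|$. This gives, with $c'\neq0$,
\[
\widehat{f_3}(t,\xi)=\frac{c'e^{-R^2|\xi|^2/2}}{|\xi|}\int_0^{t|\xi|/R}e^{iyR|\xi|/2}e^{-y^2/8}\,dy+O(1).
\]
On $\Omega$ we have $t|\xi|/R\geq1$ and $R|\xi|\leq R^{-1/4}$. Hence $|\widehat{f_3}(t,\xi)|\gtrsim|\xi|^{-1}$ there, and
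\[
\big\||\xi|^{-1/2}\widehat{f_3}(t)\big\|_{L^2(\Omega)}\gtrsim\ell(R)^{1/2}.
\]

On the other hand, the part of $f_3(t)$ in $|x|\leq R$ has $L^1$ norm $O(R\|f_3(t)\|_{Z_a})$. It therefore contributes $O(R^{-1/4}\|f_3(t)\|_{Z_a})$ to the left-hand side. By Hardy's inequality $\||\xi|^{-1/2}\widehat g\|\lesssim\||x|^{1/2}g\|$, the part in $|x|>R$ contributes $O(\ell(R)^{-a}\|f_3(t)\|_{Z_a})$. Thus $\|f_3(t)\|_{Z_a}\gtrsim\ell(R)^{a+1/2}$. The norm of the bilinear map at time $t$ is then at least $c\,\ell(R)^{1/2-a}$, which is unbounded if $a<1/2$. This proves (ii). \qed

\section{Technical estimates}\label{S6}

\subsection{Linear estimates}
Let $\Lambda(\xi)=\pm(b^2+c^2|\xi|^2)^{1/2}$ with $b,c>0$. All derivatives of $\Lambda$ of positive order are bounded, $\nabla\Lambda$ is injective, and
\begin{equation}\label{Hess}
\pm\nabla^2\Lambda\gtrsim K^{-3},\qquad|\det\nabla^2\Lambda|\gtrsim K^{-5}\qquad\text{for }|\xi|\lesssim K.
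\end{equation}
If $\chi$ is a smooth cutoff to frequencies $O(K)$, then \cite[Lemma 5.2]{IP} gives
\begin{equation}\label{disp}
\|e^{-it\Lambda}\chi(D)h\|_{L^\infty}\lesssim K^3|t|^{-3/2}\|h\|_{L^1}.
\end{equation}
By the theorem of Keel and Tao \cite{KeT}, applied after rescaling time by $K^2$, it follows that
\begin{equation}\label{Str}
\|e^{-it\Lambda}\chi(D)h\|_{L^q_tL^p_x}\lesssim K\|h\|,\qquad 2/q+3/p=3/2,\quad q\geq2.
\end{equation}

An estimate for free waves in a norm of type $L^q_tL^p_x$ extends to time-dependent profiles in $U^q$, by summing over the steps of an atom. If $q\geq2$, it extends in the same way to profiles in $U^2$, even when the norm contains an outer $\ell^2$ sum. The following lemma is a variant of the interpolation argument in \cite{HHK}.

\begin{lemma}\label{UV}
Let $g$ be continuous, with $\|g\|_{V^2(I)}\leq A$ and $\|g\|_{V^1(I)}\leq A'$, where $A\leq A'$. Then $\|g\|_{U^2(I)}\lesssim A\,\ell(A'/A)$, and $\|g\|_{U^q(I)}\lesssim_qA$ for $q>2$.
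\end{lemma}

\begin{proof}
For $n\geq0$, define a step function $g_n$ by freezing the value of $g$ until $g$ has moved a distance $2^{-n}A$, and then repeating. We have $\|g-g_n\|\leq2^{-n}A$ at all times, and $g_n$ has $O(\min(4^n,2^nA'/A))$ steps. Hence
\[
\|g_{n+1}-g_n\|_{U^q}\lesssim2^{-n}A\min(4^n,2^nA'/A)^{1/q}.
\]
Both claims follow by summing over $n$.
\end{proof}

Given a vertex $x_0\in\R^3$ and an aperture $\lambda>0$, we partition the half-space $t>0$ into the cones
\begin{equation}\label{cones}
\Gamma_v:=\big\{(t,x):(x-x_0)/t\in v+[0,\lambda)^3\big\},\qquad v\in\lambda\Z^3.
\end{equation}

\begin{lemma}\label{cone}
Let $\rho\geq1$, let $g(t)$ be supported in $\{|x-x_0|\lesssim\rho\}$, and let $u:=e^{-it\Lambda}\Pt_Kg$.

(i) If $\lambda=1/\rho$ and $J\subseteq[\rho^2,\infty)$ is an interval, then
\[
\big\|\|\one_Jt^{3/2}u\|_{L^\infty(\Gamma_v)}\big\|_{\ell^2_v}\lesssim K^6\rho^{3/2}\|g\|_{U^2(J)}.
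\]

(ii) If $\rho\geq\sqrt T$, $\lambda=\rho/T$, and $(q,p)$ is as in \eqref{Str}, then
\[
\big\|\|\one_{I_T}u\|_{L^q_tL^p_x(\Gamma_v)}\big\|_{\ell^2_v}+\lambda^{-1/2}\big\|\|\one_{I_T}u\|_{L^2_tL^\infty_x(\Gamma_v)}\big\|_{\ell^2_v}\lesssim K^4\|g\|_{U^2(I_T)}.
\]
\end{lemma}

\begin{proof}
We may assume that $x_0=0$ and that $g$ does not depend on time. In both cases $\lambda t\geq\rho\geq1/\lambda$ at the relevant times. Let $\chi_k(\xi)=\chi_0(\xi/\lambda-k)$, $k\in\Z^3$, be a smooth partition of unity with $\chi_0$ compactly supported. We keep only the $k$ for which $\chi_k(D)\Pt_K\neq0$, and set $v_k:=\nabla\Lambda(\lambda k)$. Since $xe^{-it\Lambda}=e^{-it\Lambda}(x+t\nabla\Lambda(D))$,
\[
\Big(\frac{x-tv_k}{\lambda t}\Big)^\alpha\chi_k(D)u=e^{-it\Lambda}\Big(\frac{\rho}{\lambda t}\cdot\frac x\rho+\frac{\nabla\Lambda(D)-v_k}{\lambda}\Big)^\alpha\chi_k(D)\Pt_Kg.
\]
For $|\alpha|\leq4$ the right-hand side is a combination, with bounded coefficients depending only on $t$, of finitely many free waves $e^{-it\Lambda}h_k$. Here $\widehat{h_k}=m_k\cdot(\rho^{-1}\partial_\xi)^\beta\widehat g$, where $m_k$ is supported in $\operatorname{supp}\chi_k\cap\{|\xi|\lesssim K\}$ and $(\rho^{-1}\partial_\xi)^{\beta'}m_k=O(1)$ for each $\beta'$. Therefore
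\[
\sum_k\|\jb{x/\rho}^2h_k\|^2\lesssim\|g\|^2.
\]

To these waves we apply \eqref{disp}, together with $\|h_k\|_{L^1}\lesssim\rho^{3/2}\|\jb{x/\rho}^2h_k\|$, for (i). We apply \eqref{Str} for the first norm in (ii). For the second norm in (ii) we use \eqref{Str} with $(q,p)=(2,6)$ and Bernstein's inequality, which gives the factor $\lambda^{1/2}$. In each case the norm of $u$ on $\Gamma_v$ is bounded by
\[
\sum_k\jb{(v-v_k)/\lambda}^{-4}e_k,
\]
where $\|e\|_{\ell^2}$ is at most a constant times $K^3\rho^{3/2}\|g\|$, $K\|g\|$, or $K\lambda^{1/2}\|g\|$, respectively.

The kernel $\jb{(v-v_k)/\lambda}^{-4}$ has sum $O(1)$ in $v$. Its sum in $k$ is $O(K^5)$. Indeed, if $\lambda\geq K$ there are only $O(1)$ values of $k$, and otherwise we compare the sum with an integral and use \eqref{Hess}. Schur's test completes the proof.
\end{proof}

\begin{lemma}
Let $g(t)$ be supported in a ball of radius $O(\rho)$, where $\rho\geq1$. Then
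\begin{equation}\label{L1Linf}
\|e^{-it\Lambda}\Pt_Kg\|_{L^1(I_T:L^\infty)}\lesssim K^4\min(T,\rho,\rho^3/T)^{1/2}\|g\|_{U^2(I_T)}.
\end{equation}
If $g$ does not depend on time and $q(D)$ is a CZ operator, then
\begin{equation}\label{L1Linf2}
\int_0^T\|e^{-it\Lambda}q(D)\Pt_Kg\|_{L^\infty}\,dt\lesssim K^4\rho^{1/2}\ell(T/\rho)\|g\|.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{L1Linf} we estimate the $L^2_tL^\infty_x$ norm and use the Cauchy--Schwarz inequality in $t$. We use \eqref{disp} if $\rho\leq\sqrt T$, Lemma \ref{cone}(ii) if $\sqrt T\leq\rho\leq T$, and \eqref{Str} with Bernstein's inequality if $\rho\geq T$.

Summing over dyadic times, and using Bernstein's inequality for $t\leq1$, gives \eqref{L1Linf2} when $q=1$. In general, \eqref{CZ} shows that $q(D)g$ is a sum over $j\geq0$ of functions supported in balls of radius $O(2^j\rho)$, with norms $O(2^{-j}\|g\|)$. The claim follows by summing over $j$.
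\end{proof}

The next lemma is the main linear estimate. It expresses the fact that a ray starting at distance $R$ from the vertex meets a cone of aperture $\lambda$ during a set of times of measure $O(\lambda/R)$ with respect to $dt/t^2$.

\begin{lemma}\label{smooth}
Let $\lambda>0$ and $x_0,v\in\R^3$. Assume that $F$ is supported in
\[
\{(t,x):t\geq\lambda^{-2},\ |x-x_0-tv|\leq2\lambda t\},
\]
and let $\B(t):=\int_0^te^{is\Lambda}F(s)\,ds$. Then
\[
\sum_{R\geq\rho_0}R\,\|Q_R\B\|_{V^2}^2\lesssim\lambda\|tF\|^2_{L^2_{t,x}},
\]
where $\rho_0=\max(2,4|x_0|)$. If $x_0=0$ and $\lambda\leq1$, one may take $\rho_0=1$.
\end{lemma}

\begin{proof}
Fix a real function $\phi\in C_c^\infty(\{|x|<1\})$ with $\|\phi\|=1$, and define the wave packet transform
\[
\mathcal{W}h(y,\eta):=(2\pi)^{-3/2}\int h(x)\,\lambda^{3/2}\phi(\lambda(x-y))\,e^{-ix\cdot\eta}\,dx.
\]
It is an isometry into $L^2(dy\,d\eta)$. By Plancherel's theorem, in $\eta$ for the first bound and in $y$ for the second,
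\begin{equation}\label{comm}
\|y\mathcal{W}h-\mathcal{W}(xh)\|_{L^2}\lesssim\lambda^{-1}\|h\|,\qquad \|\nabla\Lambda(\eta)\mathcal{W}h-\mathcal{W}(\nabla\Lambda(D)h)\|_{L^2}\lesssim\lambda\|h\|.
\end{equation}

Let $h_s:=e^{is\Lambda}F(s)$ and
\[
z(s,y,\eta):=\frac{y-x_0}{\lambda s}+\frac{\nabla\Lambda(\eta)-v}{\lambda}.
\]
We have the identity
\[
\big(x-x_0+s(\nabla\Lambda(D)-v)\big)h_s=e^{is\Lambda}\big[(x-x_0-sv)F(s)\big].
\]
Using \eqref{comm}, the support of $F$, and $\lambda^{-1}\leq\lambda s$, we deduce that
\begin{equation}\label{w1}
\iint\jb{z}^2|\mathcal{W}h_s|^2\,dy\,d\eta\lesssim\|F(s)\|^2.
\end{equation}
On the other hand, $z$ is an affine function of $1/s$, with slope $(y-x_0)/\lambda$. Therefore
\begin{equation}\label{w2}
\int_{\lambda^{-2}}^\infty\jb{z}^{-2}\,\frac{ds}{s^2}\lesssim\min\Big(\lambda^2,\frac{\lambda}{|y-x_0|}\Big).
\end{equation}
Let $\mathcal{A}(y,\eta):=\int|\mathcal{W}h_s(y,\eta)|\,ds$. The Cauchy--Schwarz inequality in $s$, together with \eqref{w1} and \eqref{w2}, gives
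\begin{equation}\label{w3}
\iint(\lambda^{-1}+|y-x_0|)\,\mathcal{A}^2\,dy\,d\eta\lesssim\lambda\|tF\|^2_{L^2_{t,x}}.
\end{equation}

Let $\Omega_R$ be the $\lambda^{-1}$-neighborhood of the support of $Q_R$. By Plancherel's theorem in $\eta$, we have $\|Q_Rh\|^2\leq\int_{\Omega_R}\int|\mathcal{W}h|^2\,d\eta\,dy$ for every $h$. Applying this to the increments of $\B$ along any partition gives
\[
\|Q_R\B\|_{V^2}^2\lesssim\int_{\Omega_R}\int\mathcal{A}^2\,d\eta\,dy.
\]
Finally, $\sum_{R\geq\rho_0}R\,\one_{\Omega_R}(y)\lesssim\lambda^{-1}+|y-x_0|$ for both choices of $\rho_0$. The lemma follows from \eqref{w3}.
\end{proof}

\subsection{Analysis of the phase}
Let $\Lambda_i(\xi)=\iota_i(b_i^2+c_i^2|\xi|^2)^{1/2}$ for $i=1,2,3$, where $\iota_1,\iota_2\in\{\pm1\}$ and $\iota_3=1$. Let $\beta_i:=\iota_ib_i$, and recall that $\Phi=\Lambda_3(\xi_1+\xi_2)-\Lambda_1(\xi_1)-\Lambda_2(\xi_2)$.

\begin{lemma}\label{phase}
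Let $\xi_i$ be in the support of the symbol of $\Pt_{K_i}$, $i=1,2$. Set $K:=\max(K_1,K_2)$, $\xi:=\xi_1+\xi_2$ and $w:=|\nabla\Lambda_1(\xi_1)-\nabla\Lambda_2(\xi_2)|$.

(i) There is a constant $C_1\geq2$ such that, if $K\geq C_1\min(K_1,K_2)$ and $w\leq K^{-3}$, then $|\Phi|\gtrsim1$.

(ii) Assume that $c_2\leq c_1$. In the parallel case, that is, when $c_1=c_2=c_3$ and $\beta_1+\beta_2=b_3$, we have
\[
|\xi_2-\beta_2\xi/b_3|+|\nabla\Lambda_3(\xi)-\nabla\Lambda_1(\xi_1)|\lesssim K^3w.
\]
In all other cases there is a nonzero polynomial $p$ of degree at most four, depending only on the parameters, such that
\[
\big|p(|\nabla\Lambda_2(\xi_2)|^2)\big|\lesssim K|\Phi|+K^4w.
\]
\end{lemma}

\begin{proof}
(i) By symmetry we may assume that $|\xi_2|\approx K$ and $\jb{\xi_1}\lesssim K/C_1$. We have $c_i-|\nabla\Lambda_i(\xi_i)|\approx\jb{\xi_i}^{-2}$. If $c_1\leq c_2$ and $C_1$ is large, this forces $w\geq K^{-2}$, which is excluded. Hence $c_1>c_2$. Then $|\nabla\Lambda_1(\xi_1)|\leq c_2+w\leq(c_1+c_2)/2$, so $|\xi_1|\lesssim1$.

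If $\iota_2=-1$ or $c_3\neq c_2$, then $|\Phi|\gtrsim K$. Otherwise,
\[
\Lambda_3(\xi)-\Lambda_2(\xi_2)=\xi_1\cdot\nabla\Lambda_2(\xi_2)+O(K^{-1})=\xi_1\cdot\nabla\Lambda_1(\xi_1)+O(K^{-1}).
\]
Therefore $\Phi=-b_1^2/\Lambda_1(\xi_1)+O(K^{-1})$, and $|\Phi|\gtrsim1$.

(ii) Let $v:=\nabla\Lambda_2(\xi_2)$ and $s:=|v|^2<c_2^2$. There is a unique $\xi_1^*$ with $\nabla\Lambda_1(\xi_1^*)=v$. It is bounded if $c_1>c_2$, and equal to $\beta_1\xi_2/\beta_2$ if $c_1=c_2$. By \eqref{Hess}, $|\xi_1-\xi_1^*|\lesssim K^3w$.

In the parallel case, $\nabla\Lambda_i(\zeta)$ is the same Lipschitz function of $\zeta/\beta_i$ for $i=1,2,3$. The points $\xi_1/\beta_1$, $\xi_2/\beta_2$ and $\xi/b_3$ are within $O(K^3w)$ of each other, and the claim follows.

In the other cases let $\Psi:=\Phi(\xi_1^*,\xi_2)=\Phi(\xi_1,\xi_2)+O(K^3w)$. It suffices to find $p$ with $|p(s)|\lesssim K|\Psi|$. Let $d_i:=1-s/c_i^2$ and $e_i:=\beta_i/\sqrt{d_i}$ for $i=1,2$. Then $\Lambda_1(\xi_1^*)=e_1$ and $\Lambda_2(\xi_2)=e_2$, while $\xi_1^*=e_1v/c_1^2$ and $\xi_2=e_2v/c_2^2$. Multiplying $\Psi$ by $\Lambda_3(\xi_1^*+\xi_2)+e_1+e_2$, we see that
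\[
\Theta:=b_3^2+c_3^2s\Big(\frac{e_1}{c_1^2}+\frac{e_2}{c_2^2}\Big)^2-(e_1+e_2)^2
\]
satisfies $|\Theta|\lesssim K|\Psi|$.

If $c_1\neq c_2$, then $d_1d_2\Theta=p_1(s)+p_2(s)\sqrt{d_1d_2}$. Here $p_1$ is a polynomial of degree at most two, and
\[
p_2(s)=-2\beta_1\beta_2\big(1-c_3^2s/(c_1c_2)^2\big).
\]
We take $p:=p_1^2-p_2^2d_1d_2$. This polynomial is nonzero, because $p_2\neq0$ and $d_1d_2$ has two simple roots. Multiplying $d_1d_2\Theta$ by the bounded quantity $p_1-p_2\sqrt{d_1d_2}$ shows that $|p(s)|\lesssim|\Theta|$.

If $c_1=c_2=c$, we take
\[
p(s):=d_1\Theta=b_3^2(1-s/c^2)-(\beta_1+\beta_2)^2(1-c_3^2s/c^4).
\]
This vanishes identically only if $c_3=c$ and $\beta_1+\beta_2=\pm b_3$. The plus sign is the parallel case. With the minus sign we have $e_1+e_2<0$, so $\Psi\geq b_3$, and we take $p:=1$ instead.
\end{proof}

\end{document}
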